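# The Bonatti–Díaz–Pujals dichotomy: optimal perturbation size, and a version beyond the $C^1$ topology

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f$ be a $C^1$ diffeomorphism of a closed Riemannian manifold $M$ of dimension $d\ge2$, and let $H(P)$ be the homoclinic class of a saddle $P$. An invariant splitting $E\oplus F$ into nonzero bundles of constant dimension is *$\ell$-dominated* if $|Df^\ell v|>2|Df^\ell u|$ for all unit vectors $u\in E_x$, $v\in F_x$.

### Known results

Extending Mañé's theorem for surfaces [M], Bonatti, Díaz and Pujals [BDP, Theorem 1] proved the following dichotomy. Either $H(P)$ has a dominated splitting, or arbitrarily $C^1$-small perturbations create any number of sinks or sources near $P$. Their quantitative version [BDP, Proposition 2.6] uses a non-explicit domination time. It depends on the perturbation size, on $d$, and on a bound for $Df^{\pm1}$.

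The dichotomy was extended to arbitrary long periodic orbits in [BGV] and to chain recurrence classes in [ABC]. Bochi and Bonatti [BB] determined the attainable Lyapunov spectra. These are $C^1$ theorems, and the quantitative constants have the same dependencies.

In finer topologies, sinks are known to arise from specific configurations such as homoclinic tangencies. The most general statement I know is announced by Gourmelon [G]. It assumes that domination fails "mechanically", through a tangency or a periodic point with eigenvalues of equal modulus.

For area-preserving surface maps, Newhouse [N] proved that $C^1$-generic maps are Anosov or have dense elliptic points. To my knowledge, this has not been proved in $C^r$ for any $r>1$.

### New results

The first theorem gives the dichotomy of [BDP], in its full generality, with the asymptotically optimal perturbation size. Throughout, tangent spaces at nearby points are identified by parallel transport.

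**Theorem A.** *Let $H(P)$ be a nontrivial homoclinic class and let $\ell\ge7$. Then one of the following holds.*

1. *$H(P)$ has an $\ell$-dominated splitting.*
2. *For all neighbourhoods $U$ of $H(P)$ and $V$ of $P$, and every $k$, there is a diffeomorphism $h$, arbitrarily $C^0$-close to the identity, with*
$$\sup\|Dh-I\|<\frac{\log\ell}{\ell},$$
*such that $h\circ f$ has $k$ sinks or sources whose orbits lie in $U$ and meet $V$.*

*For every $d\ge2$, every $0<c<1$ and all large $\ell$, the statement becomes false if $(\log\ell)/\ell$ is replaced by $c(\log\ell)/\ell$.*

The bound does not depend on $f$, the metric or the dimension.

The second theorem takes the dichotomy to a Hölder topology, with no assumption on how domination fails. Let $S$ be a closed connected surface with an area form $\omega$. "Area-preserving" means $f^*\omega=\omega$. Fix $0<\alpha\le1/120$.

**Theorem B.** *Let $P$ be a saddle of a $C^2$ area-preserving diffeomorphism $f$ of $S$. Then one of the following holds.*

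1. *$H(P)$ is uniformly hyperbolic.*
2. *For all $U,V,k$ as above, there is $g$ arbitrarily $C^{1+\alpha}$-close to $f$ with $k$ sinks and $k$ sources whose orbits lie in $U$ and meet $V$. There is also an area-preserving $g$, arbitrarily $C^{1+\alpha}$-close to $f$, with an elliptic periodic orbit that lies in $U$ and meets $V$.*

**Theorem C.** *Let $f$ be a $C^\infty$ area-preserving diffeomorphism of $S$ that is not Anosov, and let $V\neq\emptyset$ be open. Then $f$ is a $C^{1+\alpha}$-limit of smooth area-preserving diffeomorphisms with an elliptic periodic point in $V$.*

*Consequently, in the $C^{1+\alpha}$-closure of the smooth area-preserving diffeomorphisms, a generic diffeomorphism is Anosov or has dense elliptic periodic points.*

Theorems B and C are proved only for area-preserving surface maps. I do not obtain a Hölder dichotomy for dissipative maps or in higher dimensions, and the exponent $1/120$ is not optimised.

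The proof of Theorem A sharpens Mañé's two-dimensional argument and uses the idea of transitions from [BDP].

For Theorem B, the difficulty is that Franks' perturbation [F] of the derivative by $t$, in a ball of radius $r$, has $C^{1+\alpha}$-size about $tr^{-\alpha}$. We replace a badly hyperbolic orbit by another one for which $r$ can be a fixed power of $t$. The tools include Lyapunov quadratic forms, as in Lewowicz [L]. Shortening orbits to gain separation is familiar from ergodic optimization [C]. Effective closing estimates for area-preserving maps appear, for a different purpose, in [AFLXZ].

## 2. Proof of Theorem A

Put $\varepsilon_0=(\log\ell)/\ell$. For $\ell\ge7$,
$$\varepsilon_0^2\Big(\frac{1+\varepsilon_0}{1-\varepsilon_0}\Big)^{\ell-1}\ge\varepsilon_0^2e^{2\varepsilon_0(\ell-1)}=(\log\ell)^2e^{-2\varepsilon_0}>2.1 .$$
So we can fix $0<\varepsilon<\varepsilon_1<\varepsilon_0$ with
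$$\varepsilon^2(1+\varepsilon)^{\ell-1}\ge2.1\,(1-\varepsilon)^{\ell-1}.\tag{1}$$

**Lemma 1.** *Let $A_0,\dots,A_{\ell-1}$ be composable isomorphisms of Euclidean spaces. Let $u,v$ be unit vectors, with images $u_i,v_i$ under $A_{i-1}\cdots A_0$. If $|v_\ell|\le2.1|u_\ell|$, there are $H_0,\dots,H_\ell$ with $\|H_i-I\|\le\varepsilon$ and*
$$H_\ell A_{\ell-1}\cdots H_1A_0H_0\,v\in\mathbb Ru_\ell .$$

*Proof.* For $0<i<\ell$, let $H_i$ be multiplication by $1+\varepsilon$ on $\mathbb Ru_i$ and by $1-\varepsilon$ on $u_i^\perp$. Put $T=A_{\ell-1}H_{\ell-1}\cdots H_1A_0$. Then
$$Tu=(1+\varepsilon)^{\ell-1}u_\ell,\qquad Tv\equiv(1-\varepsilon)^{\ell-1}v_\ell\pmod{\mathbb Ru_\ell}.$$
One of the two vectors $w=v\pm\varepsilon u$ satisfies $|Tw|\ge\varepsilon(1+\varepsilon)^{\ell-1}|u_\ell|$. By (1), the distance from $Tw$ to $\mathbb Ru_\ell$ is at most $\varepsilon|Tw|$. Rank-one perturbations $H_0,H_\ell$ of the identity, of size at most $\varepsilon$, therefore send $v$ to $w$ and $Tw$ into $\mathbb Ru_\ell$. ∎

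Assume from now on that $H(P)$ has no $\ell$-dominated splitting.

**Lemma 2.** *For each $1\le j<d$, some finite segment $y_0,\dots,y_n$ of a transverse homoclinic orbit of $P$ has the following property. For all subspaces $E,F\subset T_{y_0}M$ of dimensions $d-j$ and $j$, there are $0\le i\le n-\ell$ and unit vectors $u\in Df^iE$, $v\in Df^iF$ with $|Df^\ell v|\le2.1|Df^\ell u|$.*

*Proof.* Suppose not. Approximate $x\in H(P)$ by the midpoints of longer and longer homoclinic segments, and pass to a limit. This gives subspaces $E_x,F_x$, of dimensions $d-j$ and $j$, such that $|Df^\ell v|\ge2.1|Df^\ell u|$ for all $i\in\mathbb Z$ and all unit $u\in Df^iE_x$, $v\in Df^iF_x$. In particular they are complementary.

They are also unique. Indeed, every vector outside $E_x$ grows exponentially faster than every vector of $E_x$, and the same holds for $F_x$ in backward time. So they form an invariant $\ell$-dominated splitting, a contradiction. ∎

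### A semigroup of return maps

Let $\Lambda$ be the compact hyperbolic set formed by the orbit of $P$ and the $d-1$ homoclinic orbits of Lemma 2. Fix a small $\eta>0$. By the shadowing lemma there is $\delta\in(0,\eta)$ such that every cyclic $\delta$-pseudo-orbit of length $n$ in $\Lambda$ is $\eta$-shadowed by a fixed point of $f^n$.

A *loop* is a $\delta$-pseudo-orbit $P=x_0,\dots,x_n=P$ in $\Lambda$. Write $A_i:T_{x_i}M\to T_{x_{i+1}}M$ for $Df(x_i)$ followed by parallel transport. Let $\mathcal S$ be the set of all products
$$H_nA_{n-1}\cdots H_1A_0,\qquad\|H_i-I\|<\varepsilon_1,$$
along all loops. It is an open subsemigroup of $GL(T_PM)$. We show that it contains $\lambda I$ for some $\lambda$ with $|\lambda|\ne1$.

*Step 1: a diagonal element.* Perturb the return derivative $B$ at $P$ so that it is diagonalisable over $\mathbb C$, with eigenvalue arguments in $\pi\mathbb Q$. Take a power and perturb again. We get $D\in\mathcal S$ that equals $\operatorname{diag}(\lambda_1>\dots>\lambda_d>0)$ in some basis $e_1,\dots,e_d$.

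*Step 2: a vanishing minor.* Fix $j$, and take a loop with the $j$-th segment of Lemma 2 in its interior. Transport $\langle e_1,\dots,e_j\rangle$ forward from the start of the loop, and $\langle e_{j+1},\dots,e_d\rangle$ backward from its end. Lemmas 2 and 1 give $T\in\mathcal S$ sending a nonzero vector of the first space into the second. So the leading $j\times j$ block of $T$ is singular.

*Step 3: factorisation.* We may keep this block singular and make the smaller leading minors nonzero. To do so, first arrange that a kernel vector of the block has nonzero last coordinate. Then perturb the first $j-1$ columns generically, and adjust the $j$-th to keep that vector in the kernel.

Eliminating the first $j-1$ rows and columns leaves a Schur complement with zero corner entry. Its other entries can be perturbed freely. Its leading $2\times2$ block is then
$$\begin{pmatrix}0&b\\c&e\end{pmatrix}=\begin{pmatrix}1&0\\e/b&1\end{pmatrix}\begin{pmatrix}0&b\\c&0\end{pmatrix},\qquad bc\ne0,$$
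and elimination continues with nonzero pivots. So we may assume $T=XWY$. Here $X$ is lower unipotent, $Y$ is upper unipotent, and $W$ is a monomial matrix with permutation $(j\ \,j{+}1)$.

*Step 4: a homothety.* The matrices $X_n=D^nXD^{-n}$ and $Y_n=D^{-n}YD^n$ tend to $I$. By openness, for large $n$,
$$D^{n+1}WD^{n+1}=(DX_n^{-1})\,D^nTD^n\,(Y_n^{-1}D)\in\mathcal S .$$
The product of these elements over $j=1,\dots,d-1$ is a monomial matrix whose permutation is a $d$-cycle. Its $d$-th power is a scalar $\lambda I$. By openness we may take $|\lambda|\ne1$.

### Realisation

Let $\gamma$ be the loop giving $\lambda I$. It contains the first point $x_*$ of the first segment of Lemma 2. This point is not on the orbit of $P$ and does not depend on $\eta$.

Fix $m$ larger than the length of $\gamma$. Follow $\gamma$ $N$ times and then the orbit of $P$ $m$ times, and let $(z_i)$ be the shadowing periodic orbit. If $\eta$ is small, this cyclic sequence has exactly one maximal run that is longer than $\gamma$ and stays within $\frac12d(x_*,\operatorname{orb}P)$ of $\operatorname{orb}P$. So its length is its minimal period.

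We have $Df(z_i)=A_i+o(1)$ uniformly as $\eta\to0$. Hence, for $\eta$ chosen small enough, there are $H_i'$ with $\|H_i'-I\|<(\varepsilon_0+\varepsilon_1)/2$ that change the return derivative to $\lambda^NB^m$.

Realise $H_i'$ in normal coordinates at $z_i$ by
$$h(x)=x+\chi(x)(H_i'-I)x .$$
Here $0\le\chi\le1$ equals $1$ near $0$ and has tiny support, and $\sup|x||\nabla\chi(x)|$ is tiny. Such a $\chi$ is obtained as a slowly varying function of $\log|x|$. Then $\sup\|Dh-I\|<\varepsilon_0$.

For large $N$ the orbit is a sink or a source of $h\circ f$. It lies in $U$ and meets $V$. Using $k$ different values of $N$, with disjoint supports, proves alternative 2.

### Optimality

Let $\varepsilon=c(\log\ell)/\ell$ and $\varphi=\arcsin\varepsilon$. Take a Smale horseshoe $\Lambda=H(P)$, with $P$ fixed, in a chart with coordinates $(s,u)\in\mathbb R^{d-1}\times\mathbb R$. Near $\Lambda$, let $Df$ be diagonal, with entries $\pm10^{-2}$ on $s$ and $\pm10$ on $u$. We construct a suitable metric.

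Choose angles $2\varphi=\psi_0\le\dots\le\psi_\ell=\pi/2-\varphi$ as follows. First $\log\tan\psi_i$ increases by steps in $[1/2,1]$ until $\psi_i=\pi/4$. Then it stays constant, and finally it increases again by steps in $[1/2,1]$. The two ramps take $O(\log\ell)$ steps. Put
$$q_i=\tan(\psi_{i+1}-\varphi)/\tan\psi_i\qquad(0\le i<\ell).$$
The quantity $\log[\tan(\psi_i-\varphi)/\tan\psi_i]$ equals $-2\varphi+O(\varphi^3)$ on the plateau. On the ramps it is $O(\varphi(\tan\psi_i+\cot\psi_i))$, which has bounded sum. Therefore
$$q_0\cdots q_{\ell-1}\asymp\varphi^{-2}e^{-2\varphi\ell}\asymp\ell^{2-2c}/(\log\ell)^2,\tag{2}$$
which exceeds $1$ for large $\ell$. Append at least $3\ell$ equal terms $q_\ell=\dots=q_L\in[10^{-5},10^{-4}]$ so that $q_0\cdots q_L=10^{-3(L+1)}$.

Choose a nonempty clopen set $\Lambda_1\subset\Lambda$ such that the sets $\Lambda_i=f^{i-1}\Lambda_1$, $1\le i\le L+1$, are disjoint. Let $\Lambda_0=\Lambda\setminus(\Lambda_1\cup\dots\cup\Lambda_L)$. For $0\le i\le L$, use near $\Lambda_i$ the metric
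$$m_i^2|ds|^2+du^2,\qquad m_0=1,\quad m_{i+1}=10^3q_im_i .$$
Slopes relative to the $u$-axis are multiplied by $10^{-3}$ in the transition $0\to0$, and by $q_i$ in the transition $i\to i+1\pmod{L+1}$. No other transitions occur. Note that $\|Df^{\pm1}\|$ is bounded on $\Lambda$ independently of $\ell$.

The eigenvalues at $P$ force any dominated splitting on $\Lambda$ to have $\dim F=1$. By uniqueness it is the coordinate splitting, and by (2) this is not $\ell$-dominated.

Now let $h$ be sufficiently $C^0$-close to the identity, with $\|Dh-I\|\le\varepsilon$. It turns vectors by at most $\varphi$. Consider a periodic orbit of $h\circ f$ in a small neighbourhood of $\Lambda$, and the cone of half-angle $2\varphi$ about the $u$-axis near $\Lambda_0$.

- The cone is preserved in the transition $0\to0$.
- Its image near $\Lambda_i$, for $i\le\ell$, has half-angle at most $\psi_i$.
- In the remaining steps, the slope is divided by at least $1000$ each time, until the half-angle is at most $2\varphi$ again. It then stays at most $2\varphi$.

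Before each application of $h$, the half-angle is at most $\pi/2-2\varphi$. So $Dh$ retains at least a third of the $u$-component, and that component grows by at least $10/3$ per iterate. The orbit is therefore not a sink. Its mean Jacobian is at most $10^{3-2d}2^d<1$, so it is not a source. This completes the proof of Theorem A. ∎

## 3. Hölder perturbations

Let $f$ be a $C^2$ area-preserving diffeomorphism of $S$, and fix a metric with area form $\omega$. Constants $C$, and the meaning of "large", depend only on $S$ and on a bound for the $C^2$ norms of $f^{\pm1}$. We use that $\|A^{-1}\|=\|A\|$ in $SL(2,\mathbb R)$.

At a point $x$ of a periodic saddle orbit $O$, let $e^s,e^u$ be unit stable and unstable vectors. Write $e^s_k=Df^ke^s$ and $e^u_k=Df^ke^u$. Define
$$a(x)^2=\sum_{k\ge0}|e^s_k|^2,\qquad b(x)^2=\sum_{k\ge0}|e^u_{-k}|^2,\qquad\theta(x)=|\omega(e^s,e^u)|,$$
$$Q(O)=\max_{x\in O}\frac{\max(a(x),b(x))}{\theta(x)} .$$
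Call $O$ *$R$-regular* if $a,b\le R$ and $\theta\ge R^{-2}$ on $O$. Since $a,b\ge1$ and $\theta\le1$, we have $a,b,\theta^{-1}\le Q(O)$ on $O$.

On an $R$-regular orbit, each tail of the two series is at most $R^2$ times its first term. Hence
$$|e^s_k|^2,\ |e^u_{-k}|^2\le R^2(1-R^{-2})^k\qquad(k\ge0).\tag{3}$$
In particular, a union of saddle orbits on which $Q$ is bounded has uniformly hyperbolic closure.

**Proposition 3.** *Let $O$ be a saddle orbit with $Q=Q(O)$ large, and let $p\in O$. There are a periodic orbit $O'$ of $f$ and a smooth area-preserving diffeomorphism $h$, fixing each point of $O'$, such that:*

- *$O'$ lies within $1/Q$ of $O$ and passes within $1/Q$ of $p$;*
- *$O'$ is elliptic for $h\circ f$;*
- *the $C^{1+\alpha}$-distance from $h\circ f$ to $f$ is at most $CQ^{119\alpha-1}$.*

No bound on the period of $O$, or on the distances between its points, is assumed.

### 3.1 Continuity at a polynomial scale

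**Lemma 4.** *Suppose $\|Df^k(x)\|\le N$ for $0\le k\le n$, and $nN^3\delta$ is sufficiently small. Then for $0\le k\le n$ and $d(x,y)\le\delta$,*
$$\|Df^k(y)-Df^k(x)\|\le CnN^4\delta,\qquad f^k(B(x,\delta))\supset B\big(f^kx,\delta/(2N)\big).$$

*Proof.* Write $\exp_{f^kx}^{-1}(f^ky)=Df^k(x)w_k$. Taylor's formula gives $|w_{k+1}-w_k|\le CN^3|w_k|^2$. By induction, $|w_0|/2\le|w_k|\le2|w_0|$. So
$$d(x,y)/(2N)\le d(f^kx,f^ky)\le2N\delta .$$
The lower bound, applied on the boundary of the ball, gives the inclusion.

The upper bound gives $Df(f^ky)=Df(f^kx)+O(N\delta)$. So $Z_k=Df^k(x)^{-1}Df^k(y)$ satisfies $Z_{k+1}=(I+O(N^3\delta))Z_k$. Hence $\|Z_k-I\|\le CnN^3\delta$, which gives the first estimate. ∎

**Lemma 5.** *Let $R$ be large, and let $x$ lie on an $R$-regular orbit. Let $n\ge0$ be least with $\|Df^n(x)\|\ge R^6$.*

*(i) We have $n\le R^3$ and $\sum_{k\ge n}|e^s_k|^2\le16R^{-6}$.*

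*(ii) If $y$ lies on an $R$-regular orbit and $d(x,y)\le R^{-31}$, then, for a suitable choice of signs,*
$$|e^s(x)-e^s(y)|\le CR^{-10},\qquad|a(x)-a(y)|\le CR^{-5/2}.$$

*The same holds with $f^{-1},e^u,b$ in place of $f,e^s,a$.*

*Proof.* By (3), $|e^u_k|^2\ge R^{-2}e^{k/R^2}$ for $k\ge0$. So $n\le R^3$.

We claim that, at any point $y$ of an $R$-regular orbit,
$$\|Df^n(y)\|\ge R^6/2\quad\Longrightarrow\quad|e^s_n(y)|\le4R^{-4}.\tag{4}$$
Indeed, $\|Df^n(y)\|\le(|e^s_n|+|e^u_n|)/\theta(y)$ and $|e^s_n|\le R$. So $|e^u_n|\ge\theta(y)R^6/4$. Area preservation gives
$$|e^s_n||e^u_n|=\theta(y)/\theta(f^ny)\le\theta(y)R^2,$$
and (4) follows. The tail of the series from $n$ on is then at most $R^2|e_n^s|^2\le16R^{-6}$. Taking $y=x$ proves (i).

For (ii), Lemma 4 with $N=CR^6$ gives
$$\|Df^k(y)-Df^k(x)\|\le CR^{3+24-31}=CR^{-4}\qquad(0\le k\le n).$$
So (4) applies to both $x$ and $y$. The map $Df^n(x)$ has norm at least $R^6$, and it sends both $e^s(x)$ and $e^s(y)$ to vectors of length at most $CR^{-4}$. Both are therefore within $CR^{-10}$ of its most contracted direction. This is the first estimate.

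It follows that $|e^s_k(x)-e^s_k(y)|\le CR^{-4}$ for $k\le n$. The triangle inequality in $\ell^2$, with the two tail bounds, gives
$$|a(x)-a(y)|\le C\sqrt n\,R^{-4}+8R^{-3}\le CR^{-5/2}.\qquad∎$$

### 3.2 Shadowing with polynomial constants

Fix $O$ as in Proposition 3. Put $R=3Q$ and $\rho=Q^{-32}$. Let $\mathcal N$ be the closed $\rho$-neighbourhood of $O$.

**Lemma 6.** *(i) For $\delta\le\rho$, every cyclic $\delta$-pseudo-orbit of length $m$ in $\mathcal N$ is $Q^4\delta$-shadowed by a fixed point of $f^m$.*

*(ii) Every periodic orbit in $\mathcal N$ is an $R$-regular saddle.*

*Proof.* For $x\in O$, split $w\in T_xS$ as $w^s+w^u$, and define
$$G_x(w)=\sum_{k\ge0}|Df^kw^s|^2-\sum_{k\ge1}|Df^{-k}w^u|^2=\frac{a^2}{\theta^2}\,\omega(w,e^u)^2-\frac{b^2-1}{\theta^2}\,\omega(w,e^s)^2 .$$
Then $\|G_x\|\le Q^2$, and
$$G_x(w)-G_{fx}(Dfw)=|w^s|^2+|w^u|^2\ge|w|^2/2 .$$
Let $x,x'\in O$ be within $R^{-31}$. By Lemma 5, the invariant directions and $\theta$ differ by at most $CQ^{-10}$ at these points. Also $a/\theta$ and $b/\theta$ differ by at most $CQ^{-3/2}$. Hence $\|G_x-G_{x'}\|\le CQ^{-1/2}$.

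Let $(y_k)_{k\in\mathbb Z/m}$ be the pseudo-orbit. Choose $x_k\in O$ within $\rho$ of $y_k$, and let $G_k$ be $G_{x_k}$ transported to $y_k$. Put
$$F_k=\exp_{y_{k+1}}^{-1}\circ f\circ\exp_{y_k},\qquad A_k=DF_k(0).$$
We have $A_k=Df(x_k)+O(\rho)$ and $d(fx_k,x_{k+1})\le C\rho\le R^{-31}$. So
$$G_k(w)-G_{k+1}(A_kw)\ge|w|^2/4,\qquad\|G_k\|\le Q^2.\tag{5}$$

(i) Let $(w_k)$ be a cyclic sequence of vectors with $|w_{k+1}-A_kw_k|\le\eta$ for all $k$. Put $g_k=G_k(w_k)$. By (5) and the arithmetic–geometric mean inequality,
$$g_{k+1}\le g_k-|w_k|^2/8+\kappa,\qquad\kappa=CQ^4\eta^2.\tag{6}$$
Thus $g_{k+1}\le\Phi(g_k)+\kappa$, where $\Phi(t)=t-|t|/(8Q^2)$ is increasing. Both $t=\max g_k$ and $t=\min g_k$ therefore satisfy $t\le\Phi(t)+\kappa$. So $|g_k|\le8Q^2\kappa$ for all $k$, and (6) gives $|w_k|\le CQ^3\eta$.

The linear operator $(w_k)\mapsto(w_{k+1}-A_kw_k)$ is therefore injective, hence invertible. Its inverse has norm at most $CQ^3$ for the supremum norm.

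Now $|F_k(0)|\le\delta$, and $F_k-A_k$ is $CQ^4\delta$-Lipschitz on the ball of radius $Q^4\delta$. The contraction principle solves $w_{k+1}=F_k(w_k)$ in that ball.

(ii) For a true orbit, $A_k=Df(y_k)$. Applying (5) to the real and imaginary parts of an eigenvector shows that the return derivative has no eigenvalue of modulus one. So the orbit is a saddle.

Summing (5) along the forward orbit of $e^s$ and the backward orbit of $e^u$ gives, at $y_k$,
$$a^2\le4G_k(e^s),\qquad b^2-1\le-4G_k(e^u).$$
So $a,b\le3Q$. Moreover,
$$1/4\le G_k(e^s)-G_k(e^u)\le Q^2|e^s-e^u|\,|e^s+e^u|=2Q^2\theta .$$
Hence $\theta\ge R^{-2}$. ∎

### 3.3 Isolating one point

**Lemma 7.** *Let $p,q\in O$ and $\sigma=Q^{-112}$. There is a periodic orbit $O'\subset\mathcal N$ with points $p',z$ such that*
$$d(p',p)\le\rho,\qquad d(z,q)\le\rho,\qquad O'\cap B(z,\sigma)=\{z\}.$$

*Proof.* We first bound the period. Partition $S$ into at most $C\delta^{-2}$ cells of diameter at most $\delta=Q^{-37}$. Make $O$ a directed graph, with an edge $x\to y$ when $f(x)$ and $y$ lie in the same cell. This graph is strongly connected.

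In a shortest path of positive length between two vertices, the vertices after the first lie in distinct cells. Join such paths from $p$ to $q$ and from $q$ to $p$. This gives a cyclic $\delta$-pseudo-orbit through $p$ and $q$, of length at most $CQ^{74}\le Q^{75}$.

By Lemma 6, we get a periodic orbit of period at most $Q^{75}$ within $Q^{-33}$ of $O$. It has marked points $p',z$ within $Q^{-33}$ of $p,q$.

Suppose the current orbit has a point $z'\ne z$ in $B(z,\sigma)$. Cutting at $z$ and $z'$ gives two shorter cyclic $\sigma$-pseudo-orbits, one starting at $z$ and one at $z'$. Keep the one containing $p'$ and shadow it. The new marked points are the shadows of $p'$ and of the starting point.

The period strictly decreases. The marked points move by at most $2Q^4\sigma$, and the new orbit lies within $Q^4\sigma$ of the old one. There are at most $Q^{75}$ such steps, so the total displacement never exceeds
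$$Q^{-33}+2Q^{75+4-112}=3Q^{-33}<\rho .$$
Thus Lemma 6 applies at every step, and the process ends with the required orbit. ∎

### 3.4 Rotating the derivative

**Lemma 8.** *Let $O'$ be a saddle orbit, let $z\in W\subset O'$, and let $0<\varphi\le\pi/4$. Let $M_t$ be the product of the maps $Df$ around $O'$, with a rotation by $t$ inserted on arrival at each point of $W$. If $|\operatorname{tr}M_t|>2$ for all $|t|\le2\varphi$, then*
$$\sum_{k\ge0,\ f^{-k}z\in W}|e^u_{-k}(z)|^2\le\frac{\pi\,\theta(z)^2}{\varphi^2}.$$

*Proof.* Let $\xi_k(t)$ and $\zeta_k(t)$ be the angles of the unstable and stable lines of the rotated cocycle at $f^kz$. Lift them continuously so that $\zeta_k-\pi<\xi_k<\zeta_k$.

Differentiating the invariance relation gives
$$\xi'_{k+1}=c_k\xi'_k+\mathbf 1_W(f^{k+1}z),$$
where the $c_k>0$ have product less than $1$ over a period. Since $\xi_k'$ is periodic in $k$, we get $\xi_k'\ge\mathbf 1_W(f^kz)\ge0$. For $\zeta_k$ the corresponding product exceeds $1$, so $\zeta'_k\le0$. Consequently
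$$\zeta_k(0)-\pi<\xi_k(t)<\zeta_k(0)\qquad(|t|\le2\varphi).$$

The arc $I_k=[\xi_k(-\varphi),\xi_k(\varphi)]$ thus contains the line of $e^u_k$ and avoids the line of $e^s_k$. It equals $Df(I_{k-1})$, enlarged by $\varphi$ at both ends when $f^kz\in W$. Since $\xi'_0\ge1$, every line of $I_0$ makes an angle at least $\varphi$ with $e^s$.

Parametrise lines at $f^kz$ by $c\mapsto\mathbb R(e^u_k+ce^s_k)$. This parameter is preserved by $Df$. So the arcs $I_k$ become an increasing sequence of intervals $J_k\ni0$.

The derivative of $c$ with respect to angle has modulus $|e^u_k+ce^s_k|^2/\theta(z)$. On at least one of the half-lines $c\ge0$, $c\le0$, we have $|e^u_k+ce^s_k|\ge|e^u_k|$. Therefore
$$|J_k|\ge|J_{k-1}|+\varphi|e^u_k|^2/\theta(z)\qquad\text{when }f^kz\in W.\tag{7}$$

For $c\in J_0$, the sine of the angle between $e^u+ce^s$ and $e^s$ is $\theta(z)/|e^u+ce^s|$, and this is at least $\sin\varphi$. Hence
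$$|J_0|\le2\theta(z)/\sin\varphi\le\pi\theta(z)/\varphi .$$
Summing (7) over $k\le0$ finishes the proof. ∎

We also use the following fact. If $A\in SL(2,\mathbb R)$ has $|\operatorname{tr}A|\le2$, then composing with an arbitrarily small rotation $\mathrm{Rot}_s$ makes it elliptic, and even of finite order. This follows from
$$\operatorname{tr}(\mathrm{Rot}_sA)=\cos s\,\operatorname{tr}A+\sin s\,(A_{12}-A_{21}).\tag{8}$$

### 3.5 Proof of Proposition 3

Choose $q\in O$ realising $Q$, and suppose first that $b(q)/\theta(q)=Q$. Take $O'$ and $z$ from Lemma 7. Both $O$ and $O'$ are $R$-regular. Let $n$ be least with $\|Df^{-n}(z)\|\ge R^6$, and put
$$W=\{f^{-k}z:0\le k<n\}.$$

*Small rotations suffice.* By Lemma 5(ii),
$$|b(z)-b(q)|\le CQ^{-5/2},\qquad|\theta(z)-\theta(q)|\le CQ^{-10}.$$
Recall that $b(q)\ge1$ and $\theta(q)\ge1/Q$. With the tail bound of Lemma 5(i), this gives
$$\sum_{0\le k<n}|e^u_{-k}(z)|^2\ge\tfrac12Q^2\theta(z)^2 .$$
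Since $\pi/9<1/2$, the conclusion of Lemma 8 fails for $\varphi=3/Q$. So $|\operatorname{tr}M_t|\le2$ for some $|t|\le6/Q$. By (8), there are rotations at the points $w\in W$, by angles $|t_w|\le7/Q$, that make the return derivative elliptic.

*There is room for the rotations.* We have $n\le R^3$, and $\|Df^{-k}(z)\|\le CQ^6$ for $0\le k\le n$. Lemma 4 for $f^{-1}$ gives
$$f^{-k}(B(z,\sigma))\supset B(f^{-k}z,\,Q^{-118}/C).$$
The orbit $O'$ is invariant and meets $B(z,\sigma)$ only at $z$. So, with $r=Q^{-119}$, the balls $B(w,r)$ for $w\in W$ are disjoint and contain no other point of $O'$.

*The perturbation.* At each $w\in W$ take a Darboux chart centred at $w$ whose differential at $w$ is an isometry. These charts can be chosen with uniformly bounded derivatives. In the chart put
$$h(x)=\mathrm{Rot}_{t_w\chi(|x|/r)}\,x,$$
where $\chi$ is a fixed smooth function equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. Put $h=\mathrm{id}$ elsewhere.

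Then $h$ is smooth and area-preserving, it fixes each point of $O'$, and $O'$ is elliptic for $h\circ f$. The $C^1$-distance from $h\circ f$ to $f$ is at most $C/Q$, and the $C^2$-distance is at most $C/(Qr)$. By interpolation, the $C^{1+\alpha}$-distance is at most
$$CQ^{-1}r^{-\alpha}=CQ^{119\alpha-1}.$$

If instead $a(q)/\theta(q)=Q$, apply this construction to $f^{-1}$. Then $O'$ is elliptic for $h\circ f^{-1}$, hence for $h^{-1}\circ f$. The map $h^{-1}$ has the same form as $h$, with opposite angles, so the same estimates hold. ∎

### 3.6 Proof of Theorem B

Suppose $H(P)$ is not hyperbolic. Take an open neighbourhood $V'$ of $P$ whose closure lies in the interior of $V$. By the Birkhoff–Smale theorem, the saddle orbits in $H(P)$ that meet $V'$ have dense union in $H(P)$. By (3), $Q$ is unbounded on them.

Since $119\alpha<1$, Proposition 3 gives a $C^2$ area-preserving $g$, arbitrarily $C^{1+\alpha}$-close to $f$, with an elliptic orbit that lies in $U$ and meets $V$.

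By (8) we may assume that its return derivative has finite order. In charts along the orbit, replace $g$ by its linear part, using a cutoff at a tiny radius $r'$. This changes $g$ by $O(r')$ in $C^1$ and by $O(1)$ in $C^2$, hence by $O(r'^{\,1-\alpha})$ in $C^{1+\alpha}$.

An iterate of the new map is the identity near the orbit. Choose $2k$ distinct periodic orbits there, lying in $U$ and meeting $V$. A $C^\infty$-small perturbation, whose derivative is a scalar close to $1$ at one point of each, makes $k$ of them sinks and $k$ of them sources. ∎

### 3.7 Proof of Theorem C

We use the smooth closing lemma of Cristofaro-Gardiner, Prasad and Zhang [CPZ, Corollary 1.2]: *a $C^\infty$-generic area-preserving diffeomorphism of a closed surface has dense periodic points.* The Hamiltonian case is due to Asaoka and Irie, and related results were obtained independently by Edtmair and Hutchings.

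Suppose that no smooth area-preserving map in some $C^{1+\alpha}$-neighbourhood of $f$ has an elliptic periodic point in $V$. Choose area-preserving maps $f_n\to f$ in $C^\infty$ with dense periodic points. Choose a nonempty open set $V'$ with $\overline{V'}\subset V$.

By (8), for large $n$ all periodic points of $f_n$ in $V$ are saddles. The constants of Proposition 3 are uniform in $n$. So there is $Q_*$, independent of $n$, such that $Q(O)\le Q_*$ for every periodic orbit $O$ of $f_n$ meeting $V'$.

These orbits are dense in the open invariant set $\Omega_n=\bigcup_{k\in\mathbb Z}f_n^k(V')$. Hence $\overline{\Omega_n}$ is hyperbolic. It satisfies (3) with $R=Q_*$, and $\theta\ge1/Q_*$ on it.

The stable and unstable manifolds of a periodic point of $\Omega_n$ lie in $\Omega_n$. By continuity of local invariant manifolds, $\overline{\Omega_n}$ contains the local stable and unstable manifolds of all its points. For $x\in\overline{\Omega_n}$, the union of the local stable manifolds through $W^u_{\rm loc}(x)$ is a neighbourhood of $x$, by invariance of domain. So $\overline{\Omega_n}$ is open, and it equals $S$.

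Thus the $f_n$ are Anosov with constants independent of $n$. These estimates pass to the limit, so $f$ is Anosov. This contradiction proves the first assertion.

The $C^{1+\alpha}$-closure of the smooth area-preserving diffeomorphisms is a Baire space. For each $V$, the maps in it that are Anosov or have an elliptic periodic point in $V$ form an open set. By the first assertion this set is dense. Intersecting over a countable basis of open sets $V$ proves the second assertion. ∎
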